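\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tv}{\widetilde{v}}

\title{Linear growth of $v_2$-periodicity and the divided $\beta$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each odd prime $p$, we prove that there is a constant $c$ such that $\beta_{sp^n/j}$ survives in the Adams--Novikov spectral sequence whenever $j\leq p^{n-c}$. Algebra allows $j$ to be at most about $p^n$, while the previously known range grew like $2^n$. It follows that a positive proportion of the divided $\beta$-family survives, and that for $p\geq5$ the least period of a $v_2$-self map of $M(p,v_1^j)$ grows linearly in $j$. As in Xu's construction of $\theta_5$, each class is a coextension followed by an extension.
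\end{abstract}

\maketitle

\section{Introduction and main results}

Fix an odd prime $p$ and put $q=2p-2$. Let $M$ be the mod $p$ Moore spectrum, $\alpha:\Sigma^qM\to M$ the Adams map, and $M(p,v_1^j)$ the cofiber of $\alpha^j$. Miller, Ravenel and Wilson \cite{MRW} computed the $2$-line of the Adams--Novikov spectral sequence (ANSS). It has one cyclic summand for each of the nonzero elements
$$\beta_{sp^n/j},\qquad p\nmid s,\quad 1\leq j\leq a_n,\quad j\leq p^n\text{ if }s=1,$$
where $a_0=1$ and $a_n=p^n+p^{n-1}-1$. For $j\leq p^{n-1}$, this element is the image of $v_2^{sp^n}\in BP_*/(p,v_1^j)$ under two connecting homomorphisms. The survival problem for this family is the following.
$$\text{How large can $j$ be, in terms of $n$, for $\beta_{sp^n/j}$ to survive in the ANSS?}$$
Its strong form asks for more.
$$\text{How large can $j$ be for $v_2^{sp^n}$ to come from $\pi_*M(p,v_1^j)$?}$$

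For $p\geq5$, Smith \cite{Sm} realized the elements with $j=1$. Toda \cite{To2} and Ravenel \cite{Ra1} showed that the odd primary Kervaire classes $\beta_{p^n/p^n}$ do not survive for $n\geq1$ and $p\geq5$. Oka \cite{Ok2} realized the elements with $j$ up to about $2^{n-1}p$: in his argument, each $p$-th power doubles $j$. Shimomura \cite{Sh} and Hong and Wang \cite{HW} improved the case $n=2$, reaching $j=p^2-1$. We know of no earlier range that grows faster than a constant times $2^n$. This leaves an exponential gap between topology and algebra.

Our main theorem closes this gap up to a constant factor.

\begin{thm}\label{main}
There is an integer $c=c(p)\geq1$ such that, for all $s\geq1$, $n>c$ and $1\leq j\leq p^{n-c}$, the element $v_2^{sp^n}\in BP_*/(p,v_1^j)$ lies in the Hurewicz image of $\pi_*M(p,v_1^j)$.
\end{thm}

\begin{cor}\label{beta}
For $p\nmid s$, $n>c$ and $j\leq p^{n-c}$, the element $\beta_{sp^n/j}$ survives and detects a homotopy class of order $p$. Among all the elements $\beta_{sp^n/j}$ in stems at most $D$, the proportion that survive is bounded away from zero as $D\to\infty$.
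\end{cor}

A range of the form $j\leq C\cdot2^n$ covers a proportion that tends to zero.

Let $P(j)$ be the least $N>0$ such that $M(p,v_1^j)$ has a self-map which acts on $BP$-homology by an element congruent to $v_2^N$ modulo $v_1$.

\begin{cor}\label{period}
For $p\geq5$ and all $j\geq1$, we have $j/2<P(j)\leq p^{c+1}j$.
\end{cor}

These results come from a general theorem on $p^k$-th powers.

\begin{thm}\label{power}
Let $R$ be a connective $p$-local $E_3$-ring spectrum, and let $v\in\pi_dR$ with $d\geq0$ even. Assume that multiplication by $v$ is injective on $BP_*R$ and on $BP_*(M\wedge R)$. Let $X\in\pi_e(R/v)$ with $e>d$ even, and let $\widetilde X\in BP_eR$ lift its Hurewicz image. Then for every $k\geq1$, the image of $\widetilde X^{p^k}$ in
$$BP_*\bigl(M\wedge R/v^{\,p^k-p^{k-1}}\bigr)$$
lies in the Hurewicz image.
\end{thm}

It also gives linear growth at higher heights. We write $I_h=(p,v_1,\dots,v_{h-1})$.

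\begin{cor}\label{heights}
For each $h\geq1$, there are a finite complex $V$ of type $h$, a $v_h$-self map $v$ of $V$ and a constant $C$ with the following property. For every $j\geq1$, the complex $V/v^j$ has a self-map of degree at most $Cj$ which acts on $BP$-homology by an element congruent modulo $I_{h+1}$ to a positive power of $v_{h+1}$.
\end{cor}

\begin{rem}
We determine the order of growth of the surviving range, not the exact range. The constant $c$ comes from a single self-map of a single finite complex, and we do not compute it.
\end{rem}

The method goes back to the inductive approach to the Kervaire invariant of Barratt, Jones and Mahowald \cite{BJM}, in which $\theta_n^2$ is the obstruction to constructing $\theta_{n+1}$. Xu \cite{Xu} proved $\theta_4^2=0$ by changing an entry of a Toda bracket for $\theta_4$. He then used this relation to write $\theta_5$ as a coextension into a $4$-cell complex followed by an extension over it. Our classes are composites of the same form, through a different middle complex.

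At an odd prime the obstruction is a multiple of the $p$-th power of the previous class, and in general it is not zero. We therefore add cells to the middle complex to kill it. Put $N=p^k$, $W=p^{k-1}$ and $2m=e-d$. The boundary of the class in Theorem \ref{power} is a composite
$$\xymatrix{S^{2mN-1}\ar[r]^-{f}&M\wedge T_W\ar[r]^-{1\wedge g}&M\wedge\Sigma^{-Wd}R.}$$
Here $T_W$ is an $R$-module with cells in dimensions $0,2m,\dots,2mW$. The map $f$ is a coextension, and $g$ is an extension of $v^W$. The extra cells cost a factor $v^W$. We pay this cost once, and not at each of $k$ inductive steps, which is why the growth rate is exactly $p$.

Several tools are borrowed. The use of $\Omega^2S^{2n+1}$ to construct infinite families is due to Mahowald \cite{Ma} and R.~Cohen \cite{Co}. Thom spectra over the stages $J_{p^i-1}$ of the James construction appear in the proof of the nilpotence theorem \cite{DHS}. The $E_3$-structures on Moore spectra and the deformation used in Section 5 are due to Burklund \cite{Bu}, who builds on Patchkoria and Pstr\k{a}gowski \cite{PP}.

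In Section 2 we deduce Theorems \ref{power} and \ref{main} from three statements whose proofs come later. Section 3 describes the complexes $T_W$ as Thom spectra. We construct the coextension in Section 4 and the extension in Section 5. Section 6 contains the remaining proofs.

\section{The proof of the main theorem}

Let $R$, $v$ and $X$ be as in Theorem \ref{power}. Fix $k\geq1$, and keep the notation $N=p^k$, $W=p^{k-1}$, $2m=e-d$. Put $R(a)=\Sigma^{-ad}R$. Multiplication by $v$ gives a sequence of $R$-modules
$$R=R(0)\to R(1)\to R(2)\to\cdots$$
with colimit $R(\infty)=v^{-1}R$, and $R(b)/R(a)=\Sigma^{-bd}R/v^{b-a}$.

View $X$ as a module map $\Sigma^{2m}R\to R(1)/R(0)$. Pulling back along it defines a module $C$ and a map $\gamma$:
$$\xymatrix{R\ar[r]\ar@{=}[d]&C\ar[r]\ar[d]^{\gamma}&\Sigma^{2m}R\ar[d]^{X}\\R(0)\ar[r]&R(1)\ar[r]&R(1)/R(0).}$$
Let $T$ be the free $E_1$-$R$-algebra on the unital module $R\to C$. It has a filtration
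$$R=T_0\to C=T_1\to T_2\to\cdots,\qquad T_i/T_{i-1}\simeq\Sigma^{2mi}R,$$
which we recall in Section 3.

We need the following three statements.

\begin{thm}\label{coext}
There are a class $x\in BP_{2m}C$, which lifts the generator of $BP_{2m}\Sigma^{2m}R$, and a class $z\in\pi_{2mN}(M\wedge T_N/T_W)$, such that the Hurewicz image of $z$ and the class $x^N\in BP_*T$ have the same image in $BP_*(M\wedge T/T_W)$.
\end{thm}

\begin{thm}\label{ext}
There is an algebra map $G:T\to R(\infty)$ which extends $\gamma$ and fits in a commutative diagram of $R$-modules
$$\xymatrix{T\ar[r]\ar[d]^{G}&T/T_W\ar[d]&T_N/T_W\ar[l]\ar[d]^{\overline g}\\R(\infty)\ar[r]&R(\infty)/R(W)&R(N)/R(W).\ar[l]}$$
\end{thm}

\begin{lem}\label{seed}
Let $R$ be the Moore spectrum $S/p^4$. It has an $E_3$-ring structure, and there are integers $a\geq2$ and $c\geq1$, with $p^c\geq a$, together with the following data.
\begin{enumerate}
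\item An element $v\in\pi_{aq}R$ whose Hurewicz image is $v_1^a$ modulo $p$.
\item A map $\mu:M\wedge R\to M$, extending the identity of $M$, with $\mu\circ(1\wedge v)=\alpha^a\circ\mu$.
\item A self-map $\phi$ of $R/v$ which acts on $BP$-homology by an element congruent to $v_2^{p^c}$ modulo $(p,v_1^a)$.
\end{enumerate}
\end{lem}

Theorem \ref{coext} is proved in Section 4, Theorem \ref{ext} in Section 5, and Lemma \ref{seed} in Section 6.

\begin{proof}[Proof of Theorem \ref{power}]
Replacing $\widetilde X$ by another lift changes $\widetilde X^N$ by an element of the ideal $(p,v^N)$. So it is enough to treat one lift. By the diagram defining $C$, the class $\gamma_*x\in BP_{2m}R(1)=BP_eR$ is a lift, and we take it to be $\widetilde X$. Then $G_*x=\widetilde X/v$ in $v^{-1}BP_*R$. Since $G$ is multiplicative,
$$G_*(x^N)=\widetilde X^N/v^N.$$

Consider the class
$$(1\wedge\overline g)_*z\in\pi_{2mN}\bigl(M\wedge R(N)/R(W)\bigr)=\pi_{Ne}\bigl(M\wedge R/v^{N-W}\bigr).$$
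By Theorems \ref{coext} and \ref{ext}, its Hurewicz image agrees with the image of $\widetilde X^N$ after mapping to $BP_*(M\wedge R(\infty)/R(W))$. That map is injective, because $v$ is injective on $BP_*(M\wedge R)$. Hence the two classes are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the data of Lemma \ref{seed}. The $BP_*$-modules $BP_*R$ and $BP_*(M\wedge R)$ have finite filtrations by suspensions of $BP_*/p$, on which $v$ acts as $v_1^a$. So the injectivity hypothesis of Theorem \ref{power} holds.

Let $X$ be the composite of $\phi^s$ with the inclusion of the bottom cell of $R/v$. Its degree $sp^c|v_2|$ is even and greater than $aq$. We have
$$\widetilde X\equiv v_2^{sp^c}\pmod{(p,v_1^a)}.$$
Put $k=n-c$ and $\ell=p^k-p^{k-1}$. Then $\widetilde X^{p^k}\equiv v_2^{sp^n}$ modulo $(p,v_1^{ap^k})$.

Since $a\geq2$, we have $a\ell\geq p^k\geq j$. Therefore $\mu$ induces a map
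$$M\wedge R/v^\ell\longrightarrow M(p,v_1^{a\ell})\longrightarrow M(p,v_1^j),$$
which is $BP_*$-linear on homology and sends $1$ to $1$. It carries the homotopy class given by Theorem \ref{power} to a class with Hurewicz image $v_2^{sp^n}$.
\end{proof}

\section{The algebra $T$ as a Thom spectrum}

Let $\one\to A$ be an object under the unit of a presentable monoidal $\infty$-category, whose tensor product preserves colimits in each variable. Regard it as a filtered object, with $\one$ in degree $0$ and $A$ in positive degrees. Let $J_\bullet(A)$ be the free $E_1$-algebra on this unital filtered object. We use the following standard properties.
\begin{itemize}
\item The colimit $J(A)$ is the free $E_1$-algebra on $\one\to A$.
\item Colimit-preserving monoidal functors preserve $J_\bullet$.
\item In a stable category, $J_i(A)/J_{i-1}(A)\simeq(A/\one)^{\otimes i}$.
\item For a pointed space, $J_\bullet$ is the James filtration \cite{Ja}.
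\end{itemize}
By definition, $T_\bullet=J_\bullet(C)$ in left $R$-modules. These form an $E_2$-monoidal category \cite{Lu}.

From now on write $J_i=J_i(S^{2m})$ and $J=J(S^{2m})\simeq\Omega S^{2m+1}$. We have $BP_*J=BP_*[u]$, where $u$ is the primitive class carried by $S^{2m}$.

Let $y\in\pi_{2m-1}R$ be the attaching map of $C$. Since $m\geq1$, it determines a based map $S^{2m}\to BGL_1R$ with Thom spectrum $C$. Extend this to a loop map $\xi:J\to BGL_1R$.

\begin{lem}\label{thom}
The module $T_i$ is the Thom spectrum of $\xi|_{J_i}$. Put $R'=BP\wedge R$. There is a based nullhomotopy of $J\to BGL_1R'$ which induces an equivalence of filtered algebras
$$BP\wedge T_\bullet\simeq R'\wedge(J_\bullet)_+.$$
\end{lem}

\begin{proof}
The Thom spectrum functor from spaces over $BGL_1R$ to $R$-modules is monoidal and preserves colimits \cite{ABG}. So it preserves $J_\bullet$, which proves the first claim.

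The spectrum $BP$ is an $E_4$-ring \cite{BM}, so $R'$ is an $E_3$-ring. The existence of $\gamma$ shows that $vy=0$. Since $v$ is injective on $\pi_*R'$, the image of $y$ in $\pi_*R'$ is zero. Choose a based nullhomotopy of $S^{2m}\to BGL_1R'$ and apply $J_\bullet$.
\end{proof}

We let $x\in BP_{2m}C$ be the class which corresponds to $u$. Then $x^i$ corresponds to $u^i$ for all $i$.

\section{A coextension}

Let $PJ$ be the based path space of $J$, and let $\Phi\subset PJ$ be the space of paths that end in $J_{W-1}$. Thus $\Phi$ is the homotopy fiber of $J_{W-1}\to J$. The map of pairs $(PJ,\Phi)\to(J,J_{W-1})$ induces a map
$$\sigma:\Sigma\Phi\longrightarrow J/J_{W-1}.$$

\begin{lem}\label{sph}
There is a stable class $z_0\in\pi_{2mN}(M\wedge\Sigma\Phi)$ such that $\sigma_*z_0$ has nonzero Hurewicz image in $H_{2mN}(J/J_{W-1};\mathbb F_p)$.
\end{lem}

\begin{proof}
Put $n=mW$ and $J'=\Omega S^{2n+1}$. The $W$-th James--Hopf invariant $H:J\to J'$ is constant on $J_{W-1}$. On the divided power algebras given by integral cohomology, it sends the generator in degree $2nb$ to
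$$\frac{(bW)!}{b!\,(W!)^b}$$
times the generator in degree $2mbW$. This number is prime to $p$, because $W$ is a power of $p$. It follows that $J_{W-1}\to J\to J'$ is a $p$-local fibration. This is the classical fibration of James and Toda; see \cite{To1}.

Therefore $H$ induces a $p$-local equivalence $\Phi\to\Omega J'=\Omega^2S^{2n+1}$. Under this equivalence, the composite
$$\Sigma\Phi\xrightarrow{\ \sigma\ }J/J_{W-1}\xrightarrow{\ H\ }J'$$
is the evaluation map.

The $p$-th summand in Snaith's splitting \cite{Sn} of $\Omega^2S^{2n+1}$ is $p$-locally a mod $p$ Moore spectrum, with cells in dimensions $2np-2$ and $2np-1$. Its top homology class suspends to the generator of $H_{2np}(J';\mathbb F_p)$; see \cite[Chapter III]{CLM}. Since $M\wedge M\simeq M\vee\Sigma M$, this top class becomes spherical after smashing with $M$. As $2np=2mN$, its suspension gives the required class $z_0$.
\end{proof}

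The next lemma identifies the class in $BP$-homology.

\begin{lem}\label{prim}
After multiplying $z_0$ by a unit, the Hurewicz image of $\sigma_*z_0$ in $BP_*(M\wedge J/J_W)$ is $u^N$.
\end{lem}

\begin{proof}
Write the Hurewicz image in $BP_*(M\wedge J/J_{W-1})$ as
$$\sum_{i=W}^Nc_iu^i,\qquad c_i\in BP_*/p.$$
By Lemma \ref{sph}, we may assume that $c_N=1$.

The composite of $\sigma$ with the reduced diagonal
$$J/J_{W-1}\longrightarrow(J/J_{W-1})\wedge J$$
factors through $\Sigma\Phi\wedge PJ$, which is contractible. Since $u$ is primitive, we get
$$\sum_{i}\ \sum_{W\leq b<i}\binom ibc_i\,u^b\otimes u^{i-b}=0.$$

Suppose that $W<i<N$. Let $p^r$ be the largest power of $p$ dividing $i$, so $r\leq k-1$. Both $i$ and $W$ are multiples of $p^r$. Hence $b=i-p^r$ satisfies $W\leq b<i$. Moreover $\binom ib$ is prime to $p$. Therefore $c_i=0$. The only other term is $c_Wu^W$, which vanishes in $J/J_W$.
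\end{proof}

\begin{proof}[Proof of Theorem \ref{coext}]
The pullback of $\xi$ to the contractible space $PJ$ has a canonical based trivialization. Taking Thom spectra of the map of pairs $(PJ,\Phi)\to(J,J_{W-1})$ gives
$$R\wedge\Sigma\Phi\longrightarrow T/T_{W-1}\longrightarrow T/T_W.$$
Let $z_1\in\pi_{2mN}(M\wedge T/T_W)$ be the image of $z_0$.

Any two based trivializations over $PJ$ are homotopic. So after smashing with $BP$ and applying Lemma \ref{thom}, the first map above becomes $R'\wedge\sigma$. By Lemma \ref{prim}, the Hurewicz image of $z_1$ is the image of $x^N$.

Finally, $R$ is connective and $T/T_N$ has its cells in dimensions at least $2mN+2$. Hence $z_1$ lifts to a class $z\in\pi_{2mN}(M\wedge T_N/T_W)$.
\end{proof}

\begin{rem}
This argument explains the choice $W=p^{k-1}$. With $W=p^{k-2}$ we would need the top cell of the $p^2$-th Snaith summand. That cell is not spherical mod $p$, because $P^1$ links the cell below it to a $p$-th power. This is the odd primary counterpart of the obstruction $\theta_n^2$.
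\end{rem}

\section{An extension}

The map $\gamma$ has a pole of order one along $v$. We must show that the induced algebra map has a pole of order at most $i$ on $T_i$. This is not formal, because we have no coherent multiplication on the filtered module $R(\bullet)$. We prove it in a deformation of the category of $R$-modules.

Put $Q=R/v$. Since $p$ is odd and $d$ is even, $Q$ has a unital multiplication as an $R$-module \cite[Theorem 1.4]{Bu}. We quote the following from \cite[Section 4]{Bu}, passing to ind-objects.

\begin{thm}[Burklund, Patchkoria--Pstr\k{a}gowski]\label{def}
There are a presentable stable $E_2$-monoidal $\infty$-category $\mathcal D$, an $E_2$-monoidal functor $\nu$ from compact $R$-modules to compact objects of $\mathcal D$, and a colimit-preserving $E_2$-monoidal functor $\mathrm{Re}$ from $\mathcal D$ to $R$-modules, with $\mathrm{Re}\circ\nu\simeq\mathrm{id}$, such that:
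\begin{enumerate}
\item $\nu$ preserves every cofiber sequence that splits after tensoring with $Q$;
\item $[\Sigma^{-s}\nu Z,\nu Q]=0$ for every compact module $Z$ and every $s>0$.
\end{enumerate}
\end{thm}

Put $\one^{b,s}=\Sigma^{-s}\nu(\Sigma^{b+s}R)$. These objects are compact and invertible, their bidegrees add under tensor product, and $\mathrm{Re}\,\one^{b,s}=\Sigma^bR$.

The cofiber sequence $R\to Q\to\Sigma^{d+1}R$ splits after tensoring with $Q$. By (1), it gives a cofiber sequence
$$\one^{d,1}\xrightarrow{\ \tv\ }\one\longrightarrow\nu Q$$
with $\mathrm{Re}\,\tv=v$. The same splitting shows that $\tv\otimes\nu Q$ is null.

Put $\Lambda_a=\one^{-ad,-a}$, and let $\Lambda$ be the colimit of the $\Lambda_a$ along $\tv$. Then
$$\mathrm{Re}\,\Lambda_a=R(a),\qquad\Lambda_a/\Lambda_{a-1}\simeq\Lambda_a\otimes\nu Q.$$

\begin{lem}\label{idem}
The object $\Lambda$ is an algebra in $\mathcal D$, and it realizes to the algebra $v^{-1}R$.
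\end{lem}

\begin{proof}
Since $\tv\otimes\nu Q$ is null, $\Lambda\otimes\nu Q=0$. The object $\Lambda/\one$ is built from twists of $\nu Q$, so $\Lambda\otimes(\Lambda/\one)=0$. Thus tensoring with $\Lambda$ is a localization. Its kernel is a two-sided ideal, so the localization is monoidal and $\Lambda$ is an algebra. Its realization is the localization of $R$ which inverts $v$.
\end{proof}

\begin{lem}\label{van}
Let $Z\in\mathcal D$ be a finite extension of objects $\one^{2mi,-i}$ with $i\leq b$. Then $[Z,\Lambda/\Lambda_b]=0$.
\end{lem}

\begin{proof}
For $a>b\geq i$, Theorem \ref{def}(2) gives
$$[\one^{2mi,-i},\Lambda_a\otimes\nu Q]=[\one^{2mi+ad,\,a-i},\nu Q]=0.$$
Hence $[Z,\Lambda_a/\Lambda_b]=0$ for all $a>b$. Since $Z$ is compact, we may pass to the colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Apply $\nu$ to $X:\Sigma^eR\to Q$ and tensor with $\Lambda_1$. This gives a map
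$$\one^{2m,-1}\longrightarrow\Lambda_1/\Lambda_0.$$
Pull back $\Lambda_1\to\Lambda_1/\Lambda_0$ along it. We obtain a cofiber sequence
$$\one\longrightarrow\widetilde C\longrightarrow\one^{2m,-1}$$
and a map $\widetilde\gamma:\widetilde C\to\Lambda_1$ under $\one$. These realize to $C$ and $\gamma$.

Put $\widetilde T_\bullet=J_\bullet(\widetilde C)$, with colimit $\widetilde T$. Then $\mathrm{Re}\,\widetilde T_\bullet=T_\bullet$, and
$$\widetilde T_i/\widetilde T_{i-1}\simeq\one^{2mi,-i}.$$
By Lemma \ref{idem}, the map $\widetilde\gamma$ extends to an algebra map $\widetilde G:\widetilde T\to\Lambda$.

We now apply Lemma \ref{van} twice. First, the composite $\widetilde T_W\to\Lambda\to\Lambda/\Lambda_W$ is null. So $\widetilde G|_{\widetilde T_W}$ lifts to $\Lambda_W$, and a choice of lift induces a map $\widetilde T/\widetilde T_W\to\Lambda/\Lambda_W$. Second, the composite
$$\widetilde T_N/\widetilde T_W\longrightarrow\Lambda/\Lambda_W\longrightarrow\Lambda/\Lambda_N$$
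is null. So its first map lifts to $\Lambda_N/\Lambda_W$. Applying $\mathrm{Re}$ gives the required diagram.
\end{proof}

The map $g$ of the introduction is the realization of the lift $\widetilde T_W\to\Lambda_W$, and $f$ is the boundary of $z$.

\section{The remaining proofs}

We use two results of Hopkins and Smith \cite[Theorem 9 and Section 3]{HS}.
\begin{itemize}
\item A finite complex of type $h\geq1$ has a self-map which acts by $v_h^{p^t}$ on $K(h)$-homology, for some $t$, and by zero on the other Morava $K$-theories.
\item A map between complexes with $v_h$-self maps commutes with suitable powers of those self-maps.
\end{itemize}

Suppose that such a complex has $BP$-homology $BP_*/I$, where $I$ has radical $I_h$. Then the self-map acts on $BP_*/I$ by a primitive element. Modulo $I_h$, this element lies in the ring $\mathbb F_p[v_h]$ of primitives of $BP_*/I_h$. It is nonzero there, since otherwise the self-map would be nilpotent \cite{DHS}. After scaling by a unit, we may therefore assume that the self-map acts by an element congruent to $v_h^{p^t}$ modulo $I_h$.

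\begin{proof}[Proof of Lemma \ref{seed}]
The spectrum $R=S/p^4$ has an $E_3$-structure by \cite[Theorem 1.2]{Bu}. Let $v$ be the restriction to the bottom cell of a $v_1$-self map of $R$, chosen as above. Multiplication by $v$ has the same effect on Morava $K$-theories as that self-map. So it is itself a $v_1$-self map.

Since $p^4$ annihilates $M$, the identity of $M$ extends to a map $\mu:M\wedge R\to M$. After replacing $v$ by a power, we have $\mu\circ(1\wedge v)=\alpha^a\circ\mu$ for some $a\geq2$. This proves (1) and (2).

The complex $R/v$ has type $2$ and cyclic $BP$-homology. Choose a self-map which acts by an element congruent to $v_2^{p^t}$ modulo $(p,v_1)$. Choose $r$ with $p^r\geq a$. The $p^r$-th iterate of this self-map acts by an element congruent to $v_2^{p^{t+r}}$ modulo $(p,v_1^a)$. So (3) holds with $c=t+r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{beta}]
Take the class of Theorem \ref{main} and apply the two boundary maps
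$$M(p,v_1^j)\longrightarrow\Sigma^{jq+1}M\longrightarrow S^{jq+2}.$$
By the geometric boundary theorem \cite[Theorem 2.3.4]{Ra2}, the result is detected by $\beta_{sp^n/j}$. This element is nonzero \cite[Theorem 2.6]{MRW}. It is not a boundary, since all differentials have length at least $2p-1$. The homotopy class factors through $M$, so it has order $p$.

For the count, write $L=sp^n$ and let $\nu_p(L)=n$. The stem of $\beta_{L/j}$ is $L(p+1)q-jq-2$, and $j<2L$. So the stem lies between $L$ and $L(p+1)q$. The number of elements in stems at most $D$ is therefore at most
$$\sum_{L\leq D}2p^{\nu_p(L)}=O(D\log D).$$
The number that we have shown to survive is at least
$$\sum_{\substack{L\leq D/((p+1)q)\\ \nu_p(L)>c}}p^{\nu_p(L)-c}.$$
For large $D$, this is at least a positive constant times $D\log D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{period}]
For $p\geq5$, the complex $M(p,v_1^j)$ has a unital multiplication \cite{Ok1}. So multiplication by the class of Theorem \ref{main}, with $s=1$, is a self-map which acts by $v_2^{p^n}$. Choose the least $n>c$ with $p^{n-c}\geq j$. Then $P(j)\leq p^n\leq p^{c+1}j$.

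Conversely, a primitive element of $BP_*/(p,v_1^j)$ which is congruent to $v_2^L$ modulo $v_1$ exists only if $j\leq a_{\nu_p(L)}$, by \cite[Theorem 5.3]{MRW}. Since $a_{\nu_p(L)}<2L$, we get $P(j)>j/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heights}]
By \cite[Theorem 1.3]{Bu}, there is a generalized Moore spectrum $R$ of type $h$ with an $E_3$-structure. As in the proof of Lemma \ref{seed}, choose $v\in\pi_dR$ whose Hurewicz image is a power of $v_h$ modulo $I_h$. Choose also $X\in\pi_e(R/v)$, with $e>d$, whose Hurewicz image is a power of $v_{h+1}$ modulo $I_{h+1}$. Both $BP_*R$ and $BP_*(M\wedge R)$ have finite filtrations by suspensions of $BP_*/I_h$. So Theorem \ref{power} applies.

Put $V=M\wedge R$. Given $j$, choose the least $k\geq1$ with $p^k-p^{k-1}\geq j$. Then $p^k\leq2pj$. Theorem \ref{power} gives a class in $\pi_{ep^k}(V/v^j)$ with Hurewicz image $\widetilde X^{p^k}\cdot1$. Both $M$ and $R/v^j$ have unital multiplications, so $V/v^j$ has one. Multiplication by this class is the required self-map, and we may take $C=2pe$.
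\end{proof}

\end{document}
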